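\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[arrow,matrix]{xy}
\usepackage{enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\bs{\backslash}
\def\St{\mathrm{St}}
\def\rank{\mathop{\mathrm{rank}}\nolimits}
\def\Hom{\mathop{\mathrm{Hom}}\nolimits}

\begin{document}
\title[Homotopy types of quotients of period domains]{Homotopy types of non-compact quotients\\ of period domains}
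\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G20, 14F35, 22E40.}
\keywords{period domain; homotopy type of algebraic variety; pluriharmonic map; lattice}
\begin{abstract}
We prove that the quotient of a period domain by a torsion-free lattice is not homotopy equivalent to a normal complex algebraic variety, nor even a homotopy retract of one, unless the associated symmetric space is Hermitian.
For compact quotients and smooth projective varieties, the statement on homotopy equivalence is due to Carlson and Toledo.
Our result covers the moduli spaces of integral Hodge structures, and determines which of them have an algebraic homotopy type at neat level.
It holds for all flag domains with compact isotropy.
The split group of type $G_2$ is a borderline case and requires its own argument.
\end{abstract}
\maketitle

\section{Introduction}
A period domain parametrizes polarized Hodge structures with given Hodge numbers, and its arithmetic quotients are the targets of period maps.
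With its natural complex structure, such a quotient is usually not an algebraic variety (Griffiths, Robles and Toledo \cite{GRT}).
We ask whether the topology alone already forbids an algebraic structure.
Carlson and Toledo \cite{CT1} answered this question for compact quotients in 1989.
In this paper we answer it for all quotients by torsion-free lattices.

\subsection{Period domains and their quotients}
Let $G$ be a connected real semisimple Lie group with trivial center and without compact factors.
Except in Corollary \ref{loc-sym}, we assume that $G$ has a compact Cartan subgroup $T$.
A {\it flag domain} is a homogeneous complex manifold $D=G/V$, where $V$ is compact and is the centralizer of a subtorus of $T$ \cite{GS}.
The connected components of non-compact period domains are examples.
Let $K\supset V$ be a maximal compact subgroup, and let $S=G/K$ be the symmetric space.
The domain $D$ is called {\it classical} if it fibers holomorphically over $S$ for some Hermitian structure on $S$.
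Let $\Gamma\subset G$ be a torsion-free lattice.

Suppose for the moment that $G$ is simple.
If $\Gamma\bs D$ is compact and $S$ is not Hermitian, then $\Gamma\bs D$ is not homotopy equivalent to a compact K\"ahler manifold by \cite{CT1}.
Kokarev and Kotschick \cite{KK} obtained a version for a larger class of compact manifolds.
If $\Gamma\bs D$ is compact and $D$ is merely non-classical, the natural complex structure is not K\"ahler by \cite{CT3}.

The difficulty of carrying the harmonic map method over to non-compact quotients is pointed out in \cite[p.~52]{CT3} and in the introduction of \cite{GRT}.
Two other methods have been used for non-classical $D$.
By means of chains of compact cycles, \cite{GRT} showed that the complex manifold $\Gamma\bs D$ is not algebraic.
By averaging currents, Liu and Shen \cite{LS} showed that it has no K\"ahler current and is not an open subset of a compact space of Fujiki class $\mathcal{C}$.
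These theorems concern the natural complex structure.
They do not exclude a different, algebraic, structure on the same manifold or on the same homotopy type.
To our knowledge this problem has remained open.

The non-compact case is the one which occurs for integral Hodge structures.
The period domains with $S$ non-Hermitian belong to indefinite quadratic forms in at least five variables.
Such forms are isotropic over $\QQ$ by Meyer's theorem, so none of the corresponding moduli spaces is compact.

\subsection{Base cycles}
We write $X=\Gamma\bs D$ and $M=\Gamma\bs S$.
There is a real analytic fiber bundle
\begin{align}\label{bundle}
\pi: X\to M
\end{align}
whose fiber is the base cycle $K/V$, a flag manifold.
In odd weight, $S$ is a Siegel space and $\pi$ assigns to a Hodge structure its Weil intermediate Jacobian (see \cite{CMP}).
As a smooth manifold, $X$ is then a bundle of flags in the Hodge bundle of a Siegel modular variety.
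So $X$ is diffeomorphic to a quasi-projective variety even when $D$ is non-classical.
For our question the relevant distinction is therefore whether $S$ is Hermitian.

\subsection{Maps from normal varieties}
We say that $X$ is a {\it homotopy retract} of $Y$ if there are continuous maps $X\to Y\to X$ whose composite is homotopic to the identity.
\begin{thm}\label{main1}
Assume that $S$ is not Hermitian, and let $\Gamma\subset G$ be a torsion-free lattice.
Then $\Gamma\bs D$ is not a homotopy retract of a normal complex algebraic variety.
In particular it is not homotopy equivalent to a normal variety, and it is not homeomorphic to any complex algebraic variety.
\end{thm}
The varieties here need not be complete or quasi-projective, and the maps need not be proper.
We will deduce Theorem \ref{main1} from the following statement on the base of (\ref{bundle}):
\begin{thm}\label{main2}
Under the same assumptions, let $Y$ be a normal variety and let $f:Y\to M$ be a continuous map which is surjective on fundamental groups.
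Then there are an integer $k$ and a local system $\calL$ of $\QQ$-vector spaces on $M$, possibly of infinite rank, such that
$$f^*:H^k(M,\calL)\to H^k(Y,f^*\calL)$$
is not injective.
\end{thm}

For integral Hodge structures we obtain a complete list.
Fix a lattice with a polarization and Hodge numbers $h^{a,b}$ of weight $w$.
If $w$ is even, let $2p$ be the sum of the $h^{a,b}$ with $a-w/2$ odd, and let $q$ be the sum of the others.
\begin{cor}\label{period}
Let $D$ be a connected component of the period domain for these data.
Let $\Gamma$ be a neat subgroup of finite index in the integral isometry group, contained in the identity component of the real isometry group.
The following are equivalent:
\begin{enumerate}[\rm (a)]
\item $\Gamma\bs D$ is diffeomorphic to a smooth quasi-projective variety;
\item $\Gamma\bs D$ is a homotopy retract of a normal variety;
\item $w$ is odd, or $p\leq 1$, or $q\in\{0,2\}$.
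\end{enumerate}
\end{cor}
Groups without a compact Cartan subgroup are covered by known results on fundamental groups.
Combining these with Theorem \ref{main2}, we get a converse to the theorem of Baily and Borel \cite{BB}:
\begin{cor}\label{loc-sym}
Let $G$ be any connected semisimple Lie group with trivial center and without compact factors, and let $\Gamma$ be an irreducible torsion-free lattice.
If $\Gamma\bs G/K$ is homotopy equivalent to a smooth quasi-projective variety, then $G/K$ is Hermitian.
\end{cor}

As in \cite{Sa} and \cite{CT1}, we replace $f$ by a pluriharmonic map and bound its rank.
Put $d=\dim_{\RR}S$.
In the compact case it is enough to know that the rank is less than $d$, because $M$ has a fundamental class.
For a non-compact arithmetic quotient the cohomology stops in degree $d-r$, where $r$ is the rational rank.
So we need a loss of rank which exceeds $r$.
Proposition \ref{abelian} shows that a non-Hermitian simple factor of complex rank $\ell$ causes a loss of at least $2\ell-2$.
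Since $r\leq \ell$, this is sufficient unless $r=\ell=2$.

\subsection{The $G_2$-case}
The only group left over is the split group of type $G_2$.
Here $d-r=6$, and our bound for the rank is also $6$.
We will show that, away from a small subset of $M$, the pluriharmonic map factors through a connected manifold of dimension $6$.
This gives the following proposition, in which $\calL_{\Gamma'}$ denotes the space of coinvariants.
\begin{prop}\label{G2}
Let $G$ be split of type $G_2$, and let $\Gamma$ and $f:Y\to M$ be as in Theorem \ref{main2}.
Let $\calL$ be a local system on $M$ with $\calL_{\Gamma'}=0$ for every subgroup $\Gamma'\subset\Gamma$ of index at most $2$.
Then $f^*$ is zero on $H^6(M,\calL)$.
\end{prop}
We will apply it to the dual of the Steinberg module.

\subsection{Further problems}
Our obstruction lies in the top cohomology of $\Gamma$.
It says nothing on whether $\Gamma$ is the fundamental group of a variety.
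It also does not apply to Zariski open subsets of arbitrary compact complex spaces, where pluriharmonic maps need not exist.

If $S$ is Hermitian and $D$ is non-classical, the manifold $\Gamma\bs D$ carries both an algebraic and a non-algebraic complex structure for neat arithmetic $\Gamma$.
One may ask whether any algebraic structure on it has the same Chern classes as the natural one.
We do not treat this question here.

\section{Pluriharmonic maps and cohomology of lattices}
A variety is an integral separated scheme of finite type over $\CC$, with the classical topology.
A local system is a locally constant sheaf of $\QQ$-vector spaces of arbitrary rank.
We identify local systems on $M$ with $\QQ[\Gamma]$-modules, and we denote their pullbacks by the same letter.
Cohomology means sheaf cohomology.
We use the following facts on subanalytic sets (\cite{BM}, \cite{Hi}):
\begin{itemize}
\item[(S1)] A compact subanalytic set of dimension $k$ is homeomorphic to a finite simplicial complex of dimension $k$.
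\item[(S2)] Let $u$ be a real analytic map of manifolds and let $Q$ be a compact subanalytic subset of its source. Then $u(Q)$ is subanalytic, of dimension at most $\max_{z\in Q}\rank du_z$.
\item[(S3)] In a connected real analytic manifold $W$, the complement $W'$ of a closed subanalytic set of codimension at least $2$ is connected, and $\pi_1(W')\to\pi_1(W)$ is surjective.
\end{itemize}
We write $\fg=\fk\oplus\fp$ for the Cartan decomposition and $\ft$ for the Lie algebra of $T$.

\subsection{Abelian subspaces}
In this subsection we assume that $G$ is simple and that $S$ is not Hermitian.
Then $\fp_{\CC}$ is an irreducible $\fk_{\CC}$-module.
Put $\ell=\dim T$.
We have $\ell\geq 2$, since the symmetric space of $\mathfrak{sl}(2,\RR)$ is Hermitian.
Let $\Delta_n$ be the set of non-compact roots, so that
$$\fp_{\CC}=\bigoplus_{\beta\in\Delta_n}\CC e_{\beta}.$$
We regard $\Delta_n$ as a graph, in which $\beta$ and $\beta'$ are joined when $\beta-\beta'$ is a root.
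Roots take real values on $i\ft$.
For $0\neq\lambda\in i\ft$ we put
$$\Delta_n(\lambda)=\{\beta\in\Delta_n\;|\;\beta(\lambda)>0\}.$$
\begin{lem}\label{conn}
The subgraph induced on $\Delta_n(\lambda)$ is non-empty and connected.
\end{lem}
\begin{proof}
Since $\fp$ generates $\fg$, the element $\lambda$ does not centralize $\fp_{\CC}$.
Together with $\Delta_n=-\Delta_n$ this shows $\Delta_n(\lambda)\neq\emptyset$.

Choose a positive system for $\fk_{\CC}$ whose roots are all non-negative on $\lambda$.
Let $\mu$ be the highest weight of the irreducible module $\fp_{\CC}$.
If $\beta\in\Delta_n$ is different from $\mu$, then $e_{\beta}$ is not a highest weight vector.
Hence $\beta+\alpha\in\Delta_n$ for some positive compact root $\alpha$.
This vertex is joined to $\beta$, and $(\beta+\alpha)(\lambda)\geq\beta(\lambda)$.
Repeating this step, we join any vertex of $\Delta_n(\lambda)$ to $\mu$ inside $\Delta_n(\lambda)$.
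\end{proof}

A complex subspace $\fa\subset\fp_{\CC}$ is called {\it abelian} if $[\fa,\fa]=0$.
\begin{prop}\label{abelian}
Every abelian subspace $\fa\subset\fp_{\CC}$ satisfies
$$2\dim_{\CC}\fa\leq\dim_{\RR}\fp-(2\ell-2).$$
\end{prop}
\begin{proof}
The abelian subspaces of a fixed dimension form a closed $T_{\CC}$-stable subvariety of a Grassmannian.
By Borel's fixed point theorem we may assume that $\fa$ is $T_{\CC}$-stable.
Then $\fa=\bigoplus_{\beta\in A}\CC e_{\beta}$ for a subset $A\subset\Delta_n$.
Recall that $[e_{\beta},e_{\beta'}]\neq 0$ if $\beta+\beta'$ is zero or a root.
Therefore $A$ and $-A$ are disjoint, and no edge joins $A$ to $-A$.
Put
$$C=\Delta_n\setminus(A\cup -A).$$
We have $C=-C$ and $|C|=\dim_{\RR}\fp-2\dim_{\CC}\fa$.

Suppose $|C|<2\ell-2$.
Then $C$ consists of at most $\ell-2$ pairs $\pm\beta$, and
$$E=\{\lambda\in i\ft\;|\;\beta(\lambda)=0\text{ for all }\beta\in C\}$$
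has dimension at least $2$.
For $0\neq\lambda\in E$ the set $\Delta_n(\lambda)$ does not meet $C$.
By Lemma \ref{conn} it meets exactly one of $A$ and $-A$.
Hence $E\setminus\{0\}$ is the disjoint union of the two open sets
$$E^{\pm}=\{\lambda\in E\;|\;\beta(\lambda)>0\text{ for some }\beta\in\pm A\}.$$
Since $E^-=-E^+$, both are non-empty.
This contradicts the connectedness of $E\setminus\{0\}$.
\end{proof}
\begin{exm}
For $\fg=\mathfrak{so}(2p,1)$ with $p\geq 2$ we have $\ell=p$ and $\dim\fp=2p$.
The proposition gives $\dim\fa\leq 1$, which is Sampson's bound \cite{Sa} and is sharp.
\end{exm}
\begin{rem}
The inequality $2\dim\fa<\dim\fp$ is proved in \cite{CT1}.
For classical groups sharp bounds are given in \cite{CT2}, and they are usually much stronger than ours.
The advantage of Proposition \ref{abelian} is that it treats all types at once.
The reduction to sets of roots goes back to Mal'cev \cite{Mal}.
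Moving upward along a linear function, as in Lemma \ref{conn}, is the device used for Balinski's theorem on graphs of polytopes \cite{Ba}.
\end{rem}

\subsection{Pluriharmonic maps on normal varieties}
We return to a semisimple group $G=G_1\times\cdots\times G_s$ with simple factors $G_j$.
Let $\ell_j$ be the complex rank of $G_j$.
We put
$$\delta(G)=\sum_{j}(2\ell_j-2),$$
where the sum is over the factors whose symmetric space is not Hermitian.

The analytic input is the following existence theorem.
For projective varieties it is due to Corlette \cite{Co}.
\begin{thm}[Jost and Zuo \cite{JZ}, Mochizuki \cite{Mo2}]\label{exist}
Let $Z$ be a smooth quasi-projective variety, and let $\rho:\pi_1(Z)\to G$ be a homomorphism with Zariski dense image.
Then there is a $\rho$-equivariant pluriharmonic map from the universal cover of $Z$ to $S$.
\end{thm}
No condition is imposed on the monodromy at infinity.
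In \cite[Chapter 25]{Mo2} the theorem is formulated for flat vector bundles; see \cite[Appendix]{Mo1} for reductive structure groups.

A pluriharmonic map $u$ from a complex manifold to $S$ or to $M$ has the following local properties (see \cite{Sa}, \cite{CT1}, \cite[\S 1]{Si}):
\begin{itemize}
\item[(P1)] $u$ is real analytic.
\item[(P2)] The composite of $u$ with a smooth convex function is plurisubharmonic.
\item[(P3)] The space $\fa_z=du(T^{1,0}_z)$ is abelian, when the tangent space at $u(z)$ is identified with $\fp$ by an element of $G$.
\item[(P4)] The pullback of the complexified tangent bundle has a holomorphic structure for which $du|_{T^{1,0}}$ is a holomorphic bundle map.
\end{itemize}
The complexified image of $du_z$ is $\fa_z+\bar{\fa}_z$.
The projection of $\fa_z$ to each simple factor is abelian.
Applying Proposition \ref{abelian} to the non-Hermitian factors, we obtain
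\begin{align}\label{rank}
\rank du_z=\dim_{\CC}(\fa_z+\bar{\fa}_z)\leq d-\delta(G).
\end{align}

Now let $\Gamma$ be a torsion-free lattice, let $Y$ be a normal variety, and let $f:Y\to M$ be surjective on fundamental groups.
By Chow's lemma and resolution of singularities there is a proper birational morphism
$$\nu:Z\to Y$$
with $Z$ smooth and quasi-projective.
Its fibers are connected by Zariski's main theorem.
\begin{lem}\label{descent}
The map $f$ is homotopic to a continuous map $h:Y\to M$ such that $u=h\circ\nu$ is pluriharmonic.
Moreover $u$ is surjective on fundamental groups.
\end{lem}
\begin{proof}
Let $\hat{Y}\to Y$ and $\hat{Z}\to Z$ be the pullbacks of the $\Gamma$-covering $S\to M$.
The space $\hat{Y}$ is connected by the assumption on $f$.
The map $\hat{\nu}:\hat{Z}\to\hat{Y}$ is proper and surjective with connected fibers.
Hence $\hat{Z}$ is connected, that is, $\pi_1(Z)\to\Gamma$ is surjective.
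By the Borel density theorem and Theorem \ref{exist} there is a $\Gamma$-equivariant pluriharmonic map $\hat{u}:\hat{Z}\to S$.

Let $F$ be a fiber of $\hat{\nu}$ and let $z_0\in F$.
By (P2) the function $\mathrm{dist}(\hat{u}(z),\hat{u}(z_0))^2$ is plurisubharmonic.
It is therefore constant on the compact connected analytic set $F$, and so $\hat{u}$ is constant on $F$.
Since $\hat{\nu}$ is a topological quotient map, $\hat{u}$ descends to a continuous equivariant map $\hat{h}:\hat{Y}\to S$.
The geodesic homotopy between $\hat{h}$ and the lift of $f$ is equivariant.
Dividing by $\Gamma$ we obtain $h$ and a homotopy to $f$.
\end{proof}

A variety has the homotopy type of a finite complex.
Choose a homotopy equivalence from such a complex to $Y$, and cover its image by finitely many closed balls in affine charts of $Y$.
Let $P$ be the union of these balls.
Then the restriction
\begin{align}\label{restr}
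H^k(Y,\calL)\to H^k(P,\calL)
\end{align}
is injective for every $k$ and every local system $\calL$.
We put
\begin{align}\label{QN}
Q=\nu^{-1}(P),\qquad N=h(P)=u(Q).
\end{align}
The set $Q$ is compact and subanalytic in $Z$.
\begin{prop}\label{vanish}
For every local system $\calL$ on $M$ and every $k>d-\delta(G)$, the map $f^*$ is zero on $H^k(M,\calL)$.
\end{prop}
\begin{proof}
By (P1), (S2) and (\ref{rank}), $N$ is a compact subanalytic set of dimension less than $k$.
Hence $H^k(N,\calL)=0$ by (S1).
The composite of $h^*$ with the injection (\ref{restr}) factors through this group.
So $h^*=0$, and $f$ is homotopic to $h$.
\end{proof}

\subsection{The top cohomology of a lattice}
We next collect what we need on $\Gamma$.
\begin{lem}\label{top}
Let $\Gamma\subset G$ be an irreducible torsion-free lattice.
After replacing $\Gamma$ by a subgroup of finite index, there are an integer $r\geq 0$ and a local system $\calL$ on $M$ with the following properties:
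\begin{enumerate}[\rm (1)]
\item $r\leq\rank_{\RR}G_j$ for every $j$;
\item $H^{d-r}(M,\calL)\neq 0$;
\item if $r\geq 2$, then all $G_j$ have the same complex type, and $\calL_{\Gamma'}=0$ for every subgroup $\Gamma'\subset\Gamma$ of finite index.
\end{enumerate}
\end{lem}
\begin{proof}
The manifold $M$ is aspherical, and it is orientable because $G$ is connected.
If $M$ is compact, we take $r=0$ and $\calL=\QQ$.

Suppose that $M$ is non-compact and $\rank_{\RR}G=1$.
By \cite{GR}, the cross section of a cusp is a closed orientable aspherical manifold of dimension $d-1$ whose fundamental group is a subgroup $\Lambda\subset\Gamma$.
We take $r=1$, and for $\calL$ the module of all functions $\Gamma/\Lambda\to\QQ$.
Shapiro's lemma gives $H^{d-1}(\Gamma,\calL)=H^{d-1}(\Lambda,\QQ)=\QQ$.

Suppose finally that $M$ is non-compact and $\rank_{\RR}G\geq 2$.
By the arithmeticity theorem \cite[Chapter IX]{Ma}, we may assume that $\Gamma$ is an arithmetic subgroup of an absolutely simple isotropic group $\mathbf{H}$ over a number field $F$.
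The $G_j$ are the identity components of the groups $\mathbf{H}(F_v)$ at the archimedean places.
They have the same complex type, and $r=\rank_F\mathbf{H}$ satisfies (1).

Let $\St$ be the Steinberg module, that is, the reduced rational homology of the Tits building of $\mathbf{H}$ over $F$ in its top degree $r-1$.
By Borel and Serre \cite[\S 11.4]{BS},
$$H_{d-r}(\Gamma,\St)\cong H^0(\Gamma,\QQ)=\QQ.$$
We take $\calL=\Hom_{\QQ}(\St,\QQ)$.
Then $H^{d-r}(\Gamma,\calL)$ is the dual of $H_{d-r}(\Gamma,\St)$, and (2) holds.

Let $\Gamma'\subset\Gamma$ have finite index.
An element of $\St$ is a finite linear combination of chambers, that is, of minimal parabolic $F$-subgroups.
Since $\Gamma'$ is Zariski dense, each of its orbits on chambers is infinite.
Hence $\St^{\Gamma'}=0$.
If $\gamma_1,\ldots,\gamma_m$ generate $\Gamma'$, this says that
$$\St\to\St^{\oplus m};\quad v\mapsto(\gamma_1v-v,\ldots,\gamma_mv-v)$$
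is injective.
Its transpose $\calL^{\oplus m}\to\calL$ is then surjective, so $\calL_{\Gamma'}=0$.
\end{proof}

\subsection{Faithful maps and base cycles}
\begin{dfn}
A continuous map $f:Y\to Y_0$ between connected manifolds or varieties is called {\it faithful} if it is surjective on fundamental groups and $f^*$ is injective on $H^k(Y_0,\calL)$ for all $k$ and all local systems $\calL$.
\end{dfn}
A composite of faithful maps is faithful, and so is a map which has a section up to homotopy.
\begin{lem}\label{faithful}
\begin{enumerate}[\rm (1)]
\item The pullback of a faithful map $f:Y\to Y_0$ to a connected finite covering of $Y_0$ is faithful.
\item The bundle $\pi:X\to M$ is faithful.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $c:Y_0'\to Y_0$ be the covering, and let $f':Y'\to Y_0'$ be the pullback.
Since $f$ is surjective on fundamental groups, $Y'$ is connected and $f'$ is surjective on fundamental groups.
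For a local system $\calL$ on $Y_0'$, the map $f'^*$ on $H^k(Y_0',\calL)$ is identified with $f^*$ on $H^k(Y_0,c_*\calL)$.

(2) The fiber $K/V$ is connected, so $\pi$ is surjective on fundamental groups.
Since $K/V$ is a flag manifold, $\chi(K/V)>0$.
Let $e$ be the Euler class of the vertical tangent bundle, which is oriented, and let $\pi_!$ be integration along the fibers.
For $a\in H^k(M,\calL)$ the projection formula gives
$$\pi_!(e\cup\pi^*a)=\chi(K/V)\,a.$$
Hence $\pi^*$ is injective.
\end{proof}
A characteristic class of the fiber is used in the same way for compact quotients in \cite{CT1}.
We can now prove the main theorems, using Proposition \ref{G2} in one case.
The proof of that proposition in \S 3 depends only on \S\S 2.1--2.2.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $f:Y\to M$ is faithful.
A connected finite covering of a normal variety is a normal variety by the Riemann existence theorem.
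So Lemma \ref{faithful} (1) allows us to replace $\Gamma$ by any subgroup of finite index.
Some such subgroup is a product of irreducible lattices in factors of $G$ (\cite[Theorem 5.22]{R}).
One of the corresponding factors of $M$ is not Hermitian, and the projection onto it is faithful.
We may therefore assume that $\Gamma$ is irreducible, and that $r$ and $\calL$ are as in Lemma \ref{top}.

Since $f^*$ is injective on $H^{d-r}(M,\calL)\neq 0$, Proposition \ref{vanish} gives $\delta(G)\leq r$.
Let $G_1$ be a non-Hermitian factor.
Since $\ell_1\geq 2$, we have
$$\ell_1\leq 2\ell_1-2\leq\delta(G)\leq r\leq\rank_{\RR}G_1\leq\ell_1.$$
All these numbers are thus equal to $2$, and $G_1$ is split of rank $2$.
The split group of type $A_2$ has no compact Cartan subgroup, and that of type $B_2$ is Hermitian.
So $G_1$ is of type $G_2$.

By Lemma \ref{top} (3), every factor of $G$ is a non-compact real form of $G_2$.
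It is therefore split and contributes $2$ to $\delta(G)$.
Since $\delta(G)=2$, we have $G=G_1$ and $d-r=6$.
Now Lemma \ref{top} (3) and Proposition \ref{G2} show that $f^*$ is zero on $H^6(M,\calL)\neq 0$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $X$ is a homotopy retract of a normal variety $Y$, the composite $Y\to X\to M$ is faithful by Lemma \ref{faithful} (2).
This contradicts Theorem \ref{main2}.

Suppose that a variety $Y$ is homeomorphic to the manifold $X$.
Its singular locus has real codimension at least $2$, so it does not disconnect any connected open subset.
Hence $Y$ is analytically irreducible at every point.
The normalization map is then finite and bijective, so it is a homeomorphism, and the first assertion applies.
\end{proof}

\subsection{Integral Hodge structures and locally symmetric spaces}
\begin{proof}[Proof of Corollary \ref{period}]
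Clearly (a) implies (b).
Suppose that (c) fails.
Then the Lie algebra is $\mathfrak{so}(2p,q)$ with $p\geq 2$ and $q\neq 0,2$.
It is simple and has a compact Cartan subalgebra.
It is not of Hermitian type, because $\mathfrak{so}(2p)\oplus\mathfrak{so}(q)$ has trivial center.
The group $\Gamma$ embeds in the adjoint group as a torsion-free lattice.
So (b) fails by Theorem \ref{main1}.

The implication from (c) to (a) is known (see \cite[Theorem 6.3]{LS}), and we recall the reason.
If $w$ is even and $pq=0$, then $D$ is a flag manifold and $\Gamma$ is trivial.
In the other cases $S$ is Hermitian.
Then $M$ is quasi-projective by \cite{BB}, and the automorphic principal $K_{\CC}$-bundle on $M$ is algebraic by \cite{Mu}.
The associated bundle with fiber the flag manifold $K/V$ is a smooth quasi-projective variety, and its underlying manifold is $\Gamma\bs D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loc-sym}]
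If $G$ has a compact Cartan subgroup, we apply Theorem \ref{main2} to a homotopy equivalence.
If it has none, then $\Gamma$ is not the fundamental group of a smooth quasi-projective variety, by the following two results.

For $G=PSL(2,\CC)$ we use Friedl and Suciu \cite{FS}: a compact $3$-manifold with empty or toroidal boundary and quasi-projective fundamental group has only graph manifolds as prime components.
This excludes hyperbolic $3$-manifolds of finite volume.

For the other groups, $H^1(\Gamma,\fg)=0$ by \cite{W}, \cite{GR} and \cite[Chapter IX]{Ma}, so $\Gamma$ is rigid.
Mochizuki \cite[Chapter 10]{Mo1}, extending Simpson \cite[\S 4]{Si}, showed that a rigid lattice can be a split quotient of the fundamental group of a smooth quasi-projective variety only if the ambient group is of Hodge type.
For $G$ this means that it has a compact Cartan subgroup.
\end{proof}

\section{The $G_2$-case}
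In this section $G$ is split of type $G_2$, so that
$$K\cong SO(4),\qquad d=8,\qquad \delta(G)=2.$$
Let $f:Y\to M$ and $\calL$ be as in Proposition \ref{G2}.
We keep the maps $\nu$, $h$, $u$ of Lemma \ref{descent} and the compact sets $P$, $Q$, $N$ of (\ref{restr}) and (\ref{QN}).

\subsection{Preliminary}
By Proposition \ref{abelian}, an abelian subspace of $\fp_{\CC}$ has dimension at most $3$.
This bound is attained, so linear algebra alone does not settle this case.
\begin{exm}
Write the long and the short compact roots as $\pm2\alpha$ and $\pm2\beta$.
The non-compact roots are $\pm\alpha\pm\beta$ and $\pm\alpha\pm3\beta$.
No two of
$$\alpha+3\beta,\qquad -\alpha+3\beta,\qquad \alpha+\beta$$
add up to zero or to a root.
Their root vectors therefore span an abelian subspace.
\end{exm}
\begin{lem}\label{no-real}
If $\fa\subset\fp_{\CC}$ is abelian of dimension $3$, then $\fa\cap\bar{\fa}=0$.
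\end{lem}
\begin{proof}
Otherwise $\fa$ contains a non-zero real element $x\in\fp$.
Then $\fa$ lies in the complexification of the centralizer $\fp^x$ of $x$ in $\fp$.
Choose a maximal abelian subspace $\fs\subset\fp$ containing $x$.
Since $G$ is split, $\fs$ is a Cartan subalgebra of $\fg$, and $\dim\fp^x-2$ is the number of pairs of opposite roots of $\fs$ which vanish on $x$.
The root system is reduced of rank $2$, so this number is at most $1$.
If it is $0$, then $\dim\fp^x=2$.
If it is $1$, then $\fp^x$ has dimension $3$ and is not abelian, by the maximality of $\fs$.
In neither case can $\fp^x_{\CC}$ contain $\fa$.
\end{proof}
We put
$$R=\{z\in Z\;|\;\dim\fa_z\leq 2\},\qquad Z^{\circ}=Z\setminus R.$$
By (P4), $R$ is a closed complex analytic subset of $Z$.
By (\ref{rank}) and Lemma \ref{no-real},
\begin{align}\label{gap}
\rank du=6\ \text{ on }Z^{\circ},\qquad \rank du\leq 4\ \text{ on }R.
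\end{align}
If $R=Z$, then $\dim N\leq 4$, and Proposition \ref{G2} follows as in the proof of Proposition \ref{vanish}.
From now on we assume $R\neq Z$.
Then $Z^{\circ}$ is connected and $\pi_1(Z^{\circ})\to\Gamma$ is surjective, by (S3) and Lemma \ref{descent}.

\subsection{The space of germs}
Let $\calN$ be the set of germs of $6$-dimensional real analytic submanifolds at points of $M$.
Let $\iota:\calN\to M$ send a germ to its base point.
Each locally closed analytic submanifold of dimension $6$ is identified with the set of its germs, and we take these sets as a basis for the topology of $\calN$.
Then $\calN$ has real analytic charts of dimension $6$, and $\iota$ is an immersion with discrete fibers.
\begin{lem}
The space $\calN$ is Hausdorff.
\end{lem}
\begin{proof}
Germs at different points are separated by $\iota$.
Take two different germs at a point $x$.
We represent them by submanifolds $L_1$ and $L_2$ of a neighborhood $U$ of $x$, where $L_1$ is connected and $L_2$ is the zero set of analytic functions on $U$.
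Suppose that $L_1$ and $L_2$ have a germ in common.
Then these functions vanish on an open subset of $L_1$, and hence on all of $L_1$.
So $L_1\subset L_2$, and the two germs at $x$ agree because the dimensions are equal.
This contradiction shows that $L_1$ and $L_2$ define disjoint open subsets of $\calN$.
\end{proof}
By (\ref{gap}) and the constant rank theorem, each $z\in Z^{\circ}$ has a neighborhood which $u$ maps submersively onto an analytic submanifold of dimension $6$.
Let $g(z)$ be the germ of this submanifold at $u(z)$.
This defines a continuous open map $g:Z^{\circ}\to\calN$ with $\iota\circ g=u$.
Its image
$$W=g(Z^{\circ})$$
is a connected, second countable, real analytic manifold of dimension $6$.
The map $\pi_1(W)\to\Gamma$ is surjective, because $\pi_1(Z^{\circ})\to\Gamma$ factors through it.

We now remove the values at which the rank drops.
Put
$$B=u(Q\cap R),\qquad P'=P\setminus h^{-1}(B),\qquad W'=W\setminus\iota^{-1}(B).$$
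By (S2) and (\ref{gap}), $B$ is a compact subanalytic subset of $N$ of dimension at most $4$.
\begin{lem}\label{Hc}
$H^6_c(W',\calL)=0$.
\end{lem}
\begin{proof}
The set $W\setminus W'$ is closed and subanalytic of codimension at least $2$ in $W$.
By (S3), $W'$ is connected and $\pi_1(W')\to\Gamma$ is surjective.
Let $\Gamma'\subset\Gamma$ be the image of the group of orientation preserving loops.
It has index at most $2$.
Poincar\'e duality gives
$$H^6_c(W',\calL)\cong H_0(W',\mathrm{or}_{W'}\otimes\calL),$$
where $\mathrm{or}_{W'}$ is the orientation system.
The right-hand side is a quotient of $\calL_{\Gamma'}=0$.
\end{proof}
\begin{lem}\label{factor}
There is a closed subset $F\subset W'$ such that $h:P'\to N\setminus B$ is a composite of proper continuous maps
$$P'\xrightarrow{\ g'\ }F\xrightarrow{\ \iota\ }N\setminus B.$$
\end{lem}
\begin{proof}
Let $y\in P'$.
The fiber $\nu^{-1}(y)$ lies in $Q$, and it does not meet $R$ because $h(y)\notin B$.
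It is connected, and $g$ maps it into the discrete set $\iota^{-1}(h(y))$.
So $g$ is constant on it.
Since $\nu$ is proper and surjective, $g$ descends to a continuous map $g':P'\to W'$ with $\iota\circ g'=h$.

Let $L\subset W'$ be compact.
The set $P\cap h^{-1}(\iota(L))$ is compact and contained in $P'$.
Since $W'$ is Hausdorff, $g'^{-1}(L)$ is closed in this set.
Hence $g'$ is proper, and $F=g'(P')$ is closed in $W'$.
Finally, if $L\subset N\setminus B$ is compact, then
$$F\cap\iota^{-1}(L)=g'(P\cap h^{-1}(L))$$
is compact.
\end{proof}

\subsection{Vanishing in degree six}
\begin{proof}[Proof of Proposition \ref{G2}]
Let $F$ be as in Lemma \ref{factor}.
We have an exact sequence
$$H^6_c(W',\calL)\to H^6_c(F,\calL)\to H^7_c(W'\setminus F,\calL).$$
The first term is zero by Lemma \ref{Hc}.
The last term is zero because $W'\setminus F$ is open in a manifold of dimension $6$.
Hence $H^6_c(F,\calL)=0$.

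By Lemma \ref{factor} there is a commutative diagram
\begin{align*}
\xymatrix{
H^6_c(N\setminus B,\calL)\ar[r]^-{\iota^*}\ar[d] & H^6_c(F,\calL)\ar[r]^-{g'^*} & H^6_c(P',\calL)\ar[d]\\
H^6(N,\calL)\ar[rr]^-{h^*} & & H^6(P,\calL)
}
\end{align*}
in which the vertical arrows are extension by zero.
The left one is surjective, since $H^6(B,\calL)=0$ by (S1).
The top row passes through the zero group, so the bottom arrow is zero.

The composite of $h^*:H^6(M,\calL)\to H^6(Y,\calL)$ with the injection (\ref{restr}) factors through the bottom arrow.
Therefore $h^*$ is zero on $H^6(M,\calL)$, and the same holds for the homotopic map $f$.
\end{proof}
\begin{rem}
The proof uses that the value $5$ does not occur in (\ref{gap}).
If $B$ had dimension $5$, it could disconnect $W$, and the fundamental groups of the pieces might have small image in $\Gamma$.
\end{rem}

\begin{thebibliography}{CMP}
\bibitem[BB]{BB} W. L. Baily and A. Borel, {\it Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. {\bf 84} (1966), 442--528.
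\bibitem[Ba]{Ba} M. L. Balinski, {\it On the graph structure of convex polyhedra in $n$-space}, Pacific J. Math. {\bf 11} (1961), 431--434.
\bibitem[BM]{BM} E. Bierstone and P. Milman, {\it Semianalytic and subanalytic sets}, Publ. Math. IH\'ES {\bf 67} (1988), 5--42.
\bibitem[BS]{BS} A. Borel and J.-P. Serre, {\it Corners and arithmetic groups}, Comment. Math. Helv. {\bf 48} (1973), 436--491.
\bibitem[CMP]{CMP} J. Carlson, S. M\"uller-Stach and C. Peters, {\it Period mappings and period domains}, 2nd ed., Cambridge Univ. Press, 2017.
\bibitem[CT1]{CT1} J. Carlson and D. Toledo, {\it Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES {\bf 69} (1989), 173--201.
\bibitem[CT2]{CT2} J. Carlson and D. Toledo, {\it Rigidity of harmonic maps of maximum rank}, J. Geom. Anal. {\bf 3} (1993), 99--140.
\bibitem[CT3]{CT3} J. Carlson and D. Toledo, {\it Compact quotients of non-classical domains are not K\"ahler}, Contemp. Math. {\bf 608} (2014), 51--57.
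\bibitem[Co]{Co} K. Corlette, {\it Flat $G$-bundles with canonical metrics}, J. Differential Geom. {\bf 28} (1988), 361--382.
\bibitem[FS]{FS} S. Friedl and A. Suciu, {\it K\"ahler groups, quasi-projective groups and 3-manifold groups}, J. London Math. Soc. {\bf 89} (2014), 151--168.
\bibitem[GR]{GR} H. Garland and M. S. Raghunathan, {\it Fundamental domains for lattices in ($\RR$-)rank 1 semisimple Lie groups}, Ann. of Math. {\bf 92} (1970), 279--326.
\bibitem[GRT]{GRT} P. Griffiths, C. Robles and D. Toledo, {\it Quotients of non-classical flag domains are not algebraic}, Algebr. Geom. {\bf 1} (2014), 1--13.
\bibitem[GS]{GS} P. Griffiths and W. Schmid, {\it Locally homogeneous complex manifolds}, Acta Math. {\bf 123} (1969), 253--302.
\bibitem[Hi]{Hi} H. Hironaka, {\it Triangulations of algebraic sets}, Proc. Sympos. Pure Math. {\bf 29} (1975), 165--185.
\bibitem[JZ]{JZ} J. Jost and K. Zuo, {\it Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. {\bf 47} (1997), 469--503.
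\bibitem[KK]{KK} G. Kokarev and D. Kotschick, {\it Fibrations and fundamental groups of K\"ahler--Weyl manifolds}, arXiv:0811.1952.
\bibitem[LS]{LS} K. Liu and Y. Shen, {\it Vanishing theorems and geometric structures on non-classical flag domains}, arXiv:2405.16536.
\bibitem[Mal]{Mal} A. I. Mal'cev, {\it Commutative subalgebras of semi-simple Lie algebras}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 9} (1945), 291--300.
\bibitem[Ma]{Ma} G. A. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Mo1]{Mo1} T. Mochizuki, {\it Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque {\bf 309} (2006).
\bibitem[Mo2]{Mo2} T. Mochizuki, {\it Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, Part 2}, Mem. Amer. Math. Soc. {\bf 185} (2007), no.~870.
\bibitem[Mu]{Mu} D. Mumford, {\it Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. {\bf 42} (1977), 239--272.
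\bibitem[R]{R} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[Sa]{Sa} J. H. Sampson, {\it Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. {\bf 49} (1986), 125--134.
\bibitem[Si]{Si} C. Simpson, {\it Higgs bundles and local systems}, Publ. Math. IH\'ES {\bf 75} (1992), 5--95.
\bibitem[W]{W} A. Weil, {\it On discrete subgroups of Lie groups II}, Ann. of Math. {\bf 75} (1962), 578--602.
\end{thebibliography}
\end{document}
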